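\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ee}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Proj}{\mathrm P}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Analytic branches of the pressure function for arbitrary products of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the pressure of an arbitrary measure on complex matrices is, for positive exponents, the maximum of finitely many real analytic functions, unless it is identically $-\infty$. No invertibility, irreducibility or contractivity is assumed. The result holds for products of several norms with independent exponents, and the bound on the number of functions is optimal. In particular, irreducibility alone implies analyticity. We also prove that the singular value pressure of any finite family of invertible matrices has finitely many phase transitions, and that this can fail for non-invertible matrices.
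\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a Borel measure on the complex $d\times d$ matrices. Its \emph{pressure} is
\begin{equation}\label{eq:normpressure}
\PP(s)=\lim_{n\to\infty}\frac1n\log\int\|v_n\cdots v_1\|^s\dd\mu^{\otimes n}(v_1,\dots,v_n),\qquad s>0 .
\end{equation}
This function controls the large deviations of random matrix products, and it enters dimension formulas for self-similar and self-affine objects. A point at which it is not analytic is called a \emph{phase transition}.

For a finite family of matrices, Feng and K\"aenm\"aki \cite{FK11} expressed $\PP$ as the maximum of the pressures of the irreducible diagonal blocks, and showed that each of these is differentiable. Analyticity has been obtained by spectral methods, going back to Le Page \cite{LP82}. Guivarc'h and Le Page \cite{GLP04,GLP16} proved it for invertible matrices which are strongly irreducible and contracting. Hautec{\oe}ur \cite{Hau25} removed invertibility and weakened strong irreducibility to irreducibility, but kept the contractivity assumption. To our knowledge this is the most general result for $s>0$. Later work concerns the dependence on $\mu$ \cite{CGLR25} and negative exponents \cite{MQ25,Rus26}, which we do not consider.

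In dimension theory one needs more than a single norm. Falconer's \emph{singular value pressure} \cite{Fal88} of a family $(A_1,\dots,A_N)$ is
\begin{equation}\label{eq:svp}
\PP_{\rm sv}(t)=\lim_{n\to\infty}\frac1n\log\sum_{i_1,\dots,i_n}\varphi^t(A_{i_n}\cdots A_{i_1}),
\end{equation}
where $\varphi^t(A)=\|{\wedge^i}A\|^{i+1-t}\|{\wedge^{i+1}}A\|^{t-i}$ for $i<t\le i+1\le d$, and $\varphi^t(A)=|\det A|^{t/d}$ for $t>d$. Fraser \cite{Fra15} proved that $\PP_{\rm sv}$ is analytic outside a finite set when the matrices are invertible and simultaneously triangularisable, and raised the question of the general case. Bochi and Morris \cite{BM18} studied general products of $m$ norms, for finitely many invertible matrices in dimensions $d_1,\dots,d_m$. They showed that there are at most $d_1\cdots d_m$ ergodic equilibrium states.

In this paper we treat products of $m$ norms for an arbitrary measure. We prove that the pressure is the maximum of at most $d_1\cdots d_m$ analytic functions, which we call \emph{branches}. For $m=1$ and an irreducible measure there is one branch, so the contractivity assumption of \cite{Hau25} can be dropped. For compactly supported measures on invertible matrices, we continue the branches to the points where some exponents vanish. This answers Fraser's question positively. We show by an example that the answer is negative without invertibility.

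The spectral part of the proof follows the scheme of \cite{GLP16,Hau25}: a Doob transform, a Doeblin--Fortet inequality, and perturbation theory. Contractivity is recovered by passing to an exterior power, a device which is classical for strongly irreducible groups \cite{BQ16}. The main difficulty is to find the branches when $m\geq2$. Block triangularisation is not sufficient, and the method of \cite{BM18} relies on the Zariski closure being a group. We keep from \cite{BM18} the idea of using irreducible components of a Zariski closure, but we work in a semigroup. To each composition factor of the tensor product we attach an idempotent of minimal rank, as in the theory of algebraic monoids \cite{Put88}. The components of two orbits associated with this idempotent are the states of two finite automata, which read a word in opposite directions (a bimachine, in the sense of \cite{Sch61}). They define a new measure whose pressure is the required branch.

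Section \ref{sec:results} states the results and Section \ref{sec:notations} outlines the proof. Sections \ref{sec:markov}, \ref{sec:qc} and \ref{sec:analytic} prove analyticity under a quasi-multiplicativity assumption. Section \ref{sec:branches} constructs the branches. Section \ref{sec:invertible} deals with vanishing exponents, and Section \ref{sec:examples} contains the examples.

\section{Main results}\label{sec:results}

\subsection{Setting}
Let $V_1,\dots,V_m$ be complex Hilbert spaces of finite dimensions $d_1,\dots,d_m\ge1$, and let
$$\cM=\End(V_1)\times\dots\times\End(V_m).$$
Elements $g=(g_1,\dots,g_m)$ of $\cM$ are multiplied componentwise. We write $\cM_*$ for the set of tuples with no zero component. Using operator norms, we put
$$\Phi_s(g)=\prod_{j=1}^m\|g_j\|^{s_j},\qquad s\in(0,\infty)^m,\qquad g^\otimes=g_1\otimes\dots\otimes g_m .$$
Let $\mu$ be a Borel measure on $\cM$. We denote by $I_\mu$ the interior of the convex set of $s\in(0,\infty)^m$ with $\int\Phi_s\dd\mu<\infty$, and we suppose that $I_\mu\ne\emptyset$. For $v_1,\dots,v_n\in\cM$ let $W_n=v_n\cdots v_1$. For $s\in I_\mu$ define
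$$Z_n(s)=\int\Phi_s(W_n)\dd\mu^{\otimes n},\qquad k(s)=\lim_{n\to\infty}Z_n(s)^{1/n},\qquad \PP(s)=\log k(s).$$
The limit exists by submultiplicativity, and $\PP$ is convex by H\"older's inequality. Tuples outside $\cM_*$ contribute nothing, so we always restrict measures to $\cM_*$, where they are locally finite. For $m=1$ we recover \eqref{eq:normpressure}.

\subsection{The analyticity of the pressure}
Take a composition series of $V_1\otimes\dots\otimes V_m$ for the operators $g^\otimes$, $g\in\supp\mu$. Let $\ell$ be the number of its factors on which these operators do not all vanish. Clearly $\ell\le d_1\cdots d_m$.

\begin{theorem}\label{th:main}
If $\ell=0$, then $\PP=-\infty$ on $I_\mu$. Otherwise there are real analytic convex functions $\PP_1,\dots,\PP_\ell$ on $I_\mu$ such that
$$\PP=\max(\PP_1,\dots,\PP_\ell).$$
\end{theorem}

The case $m=1$ contains the main theorem of \cite{Hau25}.

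\begin{corollary}\label{cor:irr}
Let $\mu$ be a measure on the complex $d\times d$ matrices which is not carried by $\{0\}$. If $\supp\mu$ has no invariant subspace other than $\{0\}$ and $\cc^d$, then $\PP$ is real analytic on $I_\mu$. In general, either $\PP=-\infty$, or $\PP$ is the maximum of at most $d$ real analytic functions.
\end{corollary}

For invertible matrices the branches extend further.

\begin{theorem}\label{th:boundary}
Let $\mu$ be a nonzero finite measure with compact support in $\prod_jGL(V_j)$. Then each branch $\PP_i$ extends real analytically to a neighbourhood of every point of $[0,\infty)^m$.
\end{theorem}

\begin{corollary}\label{cor:svp}
Let $A_1,\dots,A_N$ be real or complex $d\times d$ matrices.
\begin{enumerate}
\item On each interval $(i,i+1)$ with $0\le i<d$, either $\PP_{\rm sv}=-\infty$, or $\PP_{\rm sv}$ is the maximum of at most $\binom di\binom d{i+1}$ real analytic functions. In the second case its phase transitions can accumulate only at $i$ and $i+1$.
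\item If the matrices are invertible, then $\PP_{\rm sv}$ is real analytic on $(0,\infty)$ outside a finite set.
\end{enumerate}
\end{corollary}

The next statement shows that these results are sharp.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item For all $d_1,\dots,d_m$ there is a finitely supported $\mu$ whose pressure is not the maximum of fewer than $d_1\cdots d_m$ real analytic functions.
\item There are two real $4\times4$ matrices, one of them singular, for which $\PP$ and $\PP_{\rm sv}$ have infinitely many phase transitions in $(0,1)$.
\end{enumerate}
\end{proposition}

\section{Notations and sketch of proof}\label{sec:notations}

\subsection{Notations}
Let $T$ be the set of products of one or more elements of $\supp\mu$. The torus $(\cc^*)^m$ acts on $\cM$ by multiplying each component by a scalar, and we call this \emph{rescaling}. Let $S$ be the closure of the set of rescaled elements of $T$. It is a semigroup. We put
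$$S_*=S\cap\cM_*,\qquad K=\{g\in S:\|g_j\|=1\text{ for all }j\}.$$
The set $K$ is compact. We write $T(\mu)$, $S_*(\mu)$, $\PP_\mu$ when several measures are involved. For $r\in\mathbb N^m$ with $r_j\geq1$, we put $g^{\wedge r}=(\wedge^{r_j}g_j)_j$ and $s/r=(s_j/r_j)_j$. Two conditions will serve as intermediate steps.

\medskip
\noindent{\bf (QM)} $S_*\neq\emptyset$, and for all $A,B\in S_*$ there is $u\in T$ with $AuB\in S_*$.

\smallskip
\noindent{\bf (Cont)} $S_*$ contains a tuple all of whose components have rank one.
\medskip

The first is a form of the quasi-multiplicativity used in \cite{FK11,BM18}. For $m=1$, the second is the contractivity assumption of \cite{Hau25}.

Points $x=(x_j)$ of $\prod_j\Proj(V_j)$ are represented by unit vectors, and $d(x,y)=\max_j\|x_j\wedge y_j\|$. For $z\in\cc^m$ we put
$$\Phi_z(g,x)=\prod_j\|g_jx_j\|^{z_j}$$
if all $g_jx_j$ are nonzero, and we then write $g\cdot x$ for the image point. Otherwise $\Phi_z(g,x)=0$, and any product containing this factor is $0$. We have $\Phi_z(gg',x)=\Phi_z(g,g'\cdot x)\Phi_z(g',x)$. For $g\in\cM_*$ let
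$$\kappa_j(g)=\|{\wedge^2}g_j\|/\|g_j\|^2\le1,\qquad\kappa(g)=\max_j\kappa_j(g).$$
On a compact metric space $X$, the H\"older space $C^\alpha(X)$ has norm $\|f\|_\alpha=\|f\|_\infty+m_\alpha(f)$, where $m_\alpha(f)$ is the H\"older constant. The letters $c,C$ denote positive constants which may depend on $\mu$ and $s$, and $a\asymp b$ means $ca\le b\le Ca$.

Besides Burnside's theorem and the Nullstellensatz, we use the following standard facts.
\begin{enumerate}
\item[(F1)] \cite{Hen93} Let $L$ be an operator on $C^\alpha(X)$, bounded for $\|\cdot\|_\alpha$ and for $\|\cdot\|_\infty$. If $\|L^nf\|_\alpha\le C\|f\|_\infty+\theta\|f\|_\alpha$ for some $n\ge1$, some $\theta<1$ and all $f$, then the essential spectral radius of $L$ is less than $1$.
\item[(F2)] \cite{Kat} Let $L_z$ be a holomorphic family of bounded operators, and let $\lambda_0$ be an isolated, algebraically simple eigenvalue of $L_{z_0}$. For $z$ near $z_0$, the Riesz projector $\Pi_z$ of $L_z$ for a small circle around $\lambda_0$ has rank one. This projector and the corresponding eigenvalue are holomorphic in $z$.
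\item[(F3)] \cite{Put88} A nonempty Zariski closed subsemigroup of a linear algebraic group is a subgroup.
\item[(F4)] \cite[Lemma II.2.3]{BL85} If the Birkhoff sums of an integrable function under a probability preserving map tend to $-\infty$ almost surely, then its integral is negative.
\end{enumerate}

\subsection{Sketch of proof}
Theorem \ref{th:main} is the combination of two statements.

\begin{theorem}\label{th:QM}
If $\mu$ satisfies {\bf (QM)}, then $\PP$ is finite and real analytic on $I_\mu$.
\end{theorem}

\begin{theorem}\label{th:decomp}
If $\ell=0$, then $\PP=-\infty$. Otherwise, to each of the $\ell$ nonzero composition factors $\tau$ one can attach a multi-index $r^\tau$ and a measure $\nu_\tau$ on $m$-tuples of matrices satisfying {\bf (QM)}, in such a way that for all $s\in I_\mu$,
$$s/r^\tau\in I_{\nu_\tau}\qquad\text{and}\qquad\PP_\mu(s)=\max_\tau\PP_{\nu_\tau}(s/r^\tau).$$
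\end{theorem}

For Theorem \ref{th:QM}, we first reduce to the case where {\bf (Cont)} also holds. We then show that $k(s)$ is an isolated simple eigenvalue of a transfer operator which is holomorphic in $s$. Theorem \ref{th:decomp} is algebraic.

\section{Construction of the Markov operators}\label{sec:markov}

\subsection{Reduction to the contracting case}

\begin{lemma}\label{lem:wedge}
Assume {\bf (QM)}. Let $A^0\in S_*$ minimise $\sum_j\rank A^0_j$, and let $r_j=\rank A_j^0$. Then $\rank B_j\ge r_j$ for all $B\in S_*$ and all $j$. The image $\mu'$ of $\mu$ under $g\mapsto g^{\wedge r}$ satisfies {\bf (QM)} and {\bf (Cont)}, and $S_*(\mu')=\{g^{\wedge r}:g\in S_*\}$. For $s\in I_\mu$ we have $s/r\in I_{\mu'}$ and $\PP_\mu(s)=\PP_{\mu'}(s/r)$.
\end{lemma}

\begin{proof}
Given $B\in S_*$, choose $u\in T$ with $BuA^0\in S_*$. The components of this tuple have ranks at most $r_j$, hence exactly $r_j$ by minimality. So $\rank B_j\ge r_j$. Compactness of $K$ now gives
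\begin{equation}\label{eq:wedge}
c\|B_j\|^{r_j}\le\|{\wedge^{r_j}}B_j\|\le\|B_j\|^{r_j},\qquad B\in S_* .
\end{equation}
Thus $\Phi_s(B)\asymp\Phi_{s/r}(B^{\wedge r})$ on $S$, both sides being zero outside $S_*$. This proves the last assertion.

By continuity and \eqref{eq:wedge}, $g\mapsto g^{\wedge r}$ maps $T$ into $T(\mu')$ and $S_*$ into $S_*(\mu')$. Conversely, an element of $S_*(\mu')$ is the limit of a sequence $(g^{(n)})^{\wedge r}$ with $g^{(n)}\in S_*$. By \eqref{eq:wedge} the sequence $(g^{(n)})$ is bounded, so the limit has the form $g^{\wedge r}$ with $g\in S_*$. Therefore $\mu'$ inherits {\bf (QM)}, and $(A^0)^{\wedge r}$ gives {\bf (Cont)}.
\end{proof}

\emph{Until the end of Section \ref{sec:analytic} we assume {\bf (QM)} and {\bf (Cont)}.} We fix $s\in I_\mu$ and $\alpha\in(0,1]$ with $2\alpha<\min_js_j$, and we abbreviate $k=k(s)$ and $Z_n=Z_n(s)$, with $Z_0=1$. Let
$$X=\{(\Ima A_j)_j:\ A\in K,\ \rank A_j=1\text{ for all }j\}\subset\prod_j\Proj(V_j).$$
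This set is nonempty and compact. If $x\in X$ comes from $A$ and $g\in S$, then $\Phi_s(g,x)>0$ if and only if $gA\in S_*$, and in that case $g\cdot x\in X$. For $\operatorname{Re}z\in I_\mu$ we can therefore define an operator on $C(X)$ by
$$\Gamma_zf(x)=\int\Phi_z(v,x)f(v\cdot x)\dd\mu(v).$$
Its iterates are $\Gamma_z^nf(x)=\int\Phi_z(W_n,x)f(W_n\cdot x)\dd\mu^{\otimes n}$.

\subsection{Two estimates}

\begin{lemma}\label{lem:lower}
There are $L\ge1$ and $c>0$ such that, for all $B\in S$ and $x\in X$,
$$\sum_{l=1}^L\int\Phi_s(BW_l,x)\dd\mu^{\otimes l}\ge c\,\Phi_s(B).$$
\end{lemma}

\begin{proof}
By homogeneity we may take $B\in K$. By {\bf (QM)}, there is a product $u$ of some number $l$ of elements of $\supp\mu$ with $\Phi_s(Bu,x)>0$. This is an open condition on the factors, so the $l$-th integral is positive at $(B,x)$. Each integral is lower semicontinuous in $(B,x)$ by Fatou's lemma. Compactness of $K\times X$ concludes the proof.
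\end{proof}

The second estimate is a version for several norms of an estimate in \cite[Section 4]{Hau25}.

\begin{lemma}\label{lem:holder}
Let $t=\operatorname{Re}z$ satisfy $t_j\ge2\alpha$ for all $j$. For $g\in S_*$, $x,y\in X$ and $f\in C^\alpha(X)$,
\begin{align}
|\Phi_z(g,x)-\Phi_z(g,y)|&\le C_z\Phi_t(g)\,d(x,y)^\alpha,\label{eq:holder1}\\
m_\alpha\big(x\mapsto\Phi_z(g,x)f(g\cdot x)\big)&\le\Phi_t(g)\big(C_z\|f\|_\infty+\kappa(g)^\alpha m_\alpha(f)\big),\label{eq:holder2}
\end{align}
where $C_z$ is locally bounded in $z$.
\end{lemma}

\begin{proof}
We may assume $g\in K$. For $0\le b\le a\le1$,
$$|a^{z_j}-b^{z_j}|\le\frac{|z_j|}{t_j}(a^{t_j}-b^{t_j})\le\frac{|z_j|}{\min(1,t_j)}(a-b)^{\min(1,t_j)} .$$
Representatives can be chosen with $\|x_j-y_j\|\le\sqrt2\,d(x,y)$, and \eqref{eq:holder1} follows.

For \eqref{eq:holder2}, suppose that $\Phi_t(g,y)\le\Phi_t(g,x)$. In view of \eqref{eq:holder1}, it remains to bound $\Phi_t(g,y)|f(g\cdot x)-f(g\cdot y)|$ when $\Phi_t(g,y)>0$. For every $j$,
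$$\Phi_t(g,y)\le\sqrt{\Phi_t(g,x)\Phi_t(g,y)}\le(\|g_jx_j\|\|g_jy_j\|)^\alpha,\qquad
\frac{\|g_jx_j\wedge g_jy_j\|}{\|g_jx_j\|\|g_jy_j\|}\le\frac{\kappa(g)\,d(x,y)}{\|g_jx_j\|\|g_jy_j\|}.$$
Hence $\Phi_t(g,y)\,d(g\cdot x,g\cdot y)^\alpha\le\kappa(g)^\alpha d(x,y)^\alpha$, as required.
\end{proof}

\subsection{$k(s)$ is an eigenvalue of $\Gamma_s$}

\begin{proposition}\label{prop:eigen}
We have $k>0$ and $k^n\le Z_n\le Ck^n$. There are a probability measure $\eta_s$ on $X$ and a strictly positive $h\in C^\alpha(X)$ such that $\eta_s\Gamma_s=k\eta_s$ and $\Gamma_sh=kh$. Moreover,
\begin{equation}\label{eq:eta}
\Phi_s(B)\le C\int\Phi_s(B,x)\dd\eta_s(x),\qquad B\in T .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lower}, $\Gamma_s1>0$ on $X$. The Schauder--Tychonoff theorem, applied to $\eta\mapsto\eta\Gamma_s/\eta(\Gamma_s1)$, gives a probability measure $\eta_s$ and $\lambda>0$ with $\eta_s\Gamma_s=\lambda\eta_s$. The $l$-th integral in Lemma \ref{lem:lower} is $\Gamma_s^l[\Phi_s(B,\cdot)](x)$, so integration against $\eta_s$ yields \eqref{eq:eta}. Taking $B=W_n$ and integrating, we get $cZ_n\le\eta_s(\Gamma_s^n1)=\lambda^n\le Z_n$. Thus $\lambda=k$, and the bounds on $Z_n$ hold.

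By \eqref{eq:holder1}, the functions $k^{-i}\Gamma_s^i1$ are bounded in $C^\alpha(X)$. A subsequence of their Ces\`aro means therefore converges uniformly to some $h\in C^\alpha(X)$, and $\Gamma_sh=kh$. Lemma \ref{lem:lower} gives $\sum_{l=1}^L\Gamma_s^l(k^{-i}\Gamma_s^i1)\ge ck^{-i}Z_i\ge c$. In the limit, $\sum_{l=1}^Lk^lh\ge c$, so $h>0$.
\end{proof}

We define the Markov operator $Q_sf=\Gamma_s(hf)/(kh)$ and the densities
$$p_n(x,g)=\frac{\Phi_s(g,x)\,h(g\cdot x)}{k^nh(x)}\asymp k^{-n}\Phi_s(g,x).$$
The probability measures $p_n(x,W_n)\dd\mu^{\otimes n}$ are consistent. They define a probability measure $\qq_x$ on sequences $(v_1,v_2,\dots)$, with expectation $\ee_x$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $v_1,\dots,v_n$. Given $\mathcal F_n$, the sequence $(v_{n+1},v_{n+2},\dots)$ has law $\qq_{W_n\cdot x}$.

\begin{lemma}\label{lem:constant}
Every continuous function $f$ with $Q_sf=f$ is constant.
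\end{lemma}

\begin{proof}
We may assume that $f$ is real. Let $x$ be a point where it is maximal. Then $f(W_n\cdot x)=f(x)$ holds $\qq_x$-almost surely. By continuity, $f(g\cdot x)=f(x)$ for every $g\in T$ with $\Phi_s(g,x)>0$, and then for every such $g\in S$. Let $y\in X$, and let $x,y$ come from $A,B\in K$. If $u\in T$ satisfies $BuA\in S_*$, then $Bu\cdot x=y$. Hence $f(y)=f(x)$.
\end{proof}

\section{Quasi-compactness of the operators $\Gamma_s$}\label{sec:qc}

\subsection{Contraction on average}
The counterpart of the next proposition in \cite{Hau25} is proved with a martingale of Radon--Nikodym derivatives. We count the occurrences of a contracting word instead. See \cite{Mor18} for a related way of separating Lyapunov exponents, by comparing two potentials.

\begin{proposition}\label{prop:contract}
The quantity $H(n)=k^{-n}\int\Phi_s(W_n)\kappa(W_n)^\alpha\dd\mu^{\otimes n}$ tends to $0$.
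\end{proposition}

\begin{proof}
It suffices to treat each $\kappa_j$ separately. Fix $j$ and put $\Phi'=\Phi_s\kappa_j^\alpha\le\Phi_s$. Since $s_j\ge2\alpha$, the function $\Phi'$ is submultiplicative.

Let $\varepsilon>0$. By {\bf (Cont)}, there is $n_0$ such that the set $\mathcal U$ of words in $(\supp\mu)^{n_0}$ with $W_{n_0}\in\cM_*$ and $\kappa_j(W_{n_0})^\alpha<\varepsilon$ is nonempty. It is relatively open, so
$$b=k^{-n_0}\int_{\mathcal U}\Phi_s(W_{n_0})\dd\mu^{\otimes n_0}>0 .$$
Let $\chi_i$ be the indicator of the event $(v_{i+1},\dots,v_{i+n_0})\in\mathcal U$, and let $N_n=\sum_{i=0}^{n-n_0}\chi_i$.

We first bound $N_n$ from below. Apply Lemma \ref{lem:lower} to the products of the words of $\mathcal U$, and integrate over $\mathcal U$. This gives $\ee_x[\chi_1+\dots+\chi_L]\ge c_1b$ for all $x$, where $c_1>0$ \emph{does not depend on $\varepsilon$}. By the Markov property, $\xi_i=\chi_{i+1}+\dots+\chi_{i+L}$ satisfies $\ee_x[\xi_i\mid\mathcal F_i]\ge c_1b$. The variables $\xi_i-\ee_x[\xi_i\mid\mathcal F_i]$ are bounded by $L$, and they are orthogonal when their indices differ by at least $L+n_0$. Also $LN_n\ge\sum_{i=0}^{n-n_0-L}\xi_i$. With $c_2=c_1/(2L)$, Chebyshev's inequality gives
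$$\sup_x\qq_x(N_n<c_2bn)\longrightarrow0 .$$
By \eqref{eq:eta}, it follows that
\begin{equation}\label{eq:few}
k^{-n}\int_{\{N_n<c_2bn\}}\Phi_s(W_n)\dd\mu^{\otimes n}\le C\int\qq_x(N_n<c_2bn)\dd\eta_s(x)\longrightarrow0 .
\end{equation}

On the other hand, submultiplicativity of $\Phi'$ and Proposition \ref{prop:eigen} give
$$\int\chi_i\,\Phi'(W_n)\dd\mu^{\otimes n}\le Z_i\cdot\varepsilon bk^{n_0}\cdot Z_{n-n_0-i}\le C\varepsilon bk^n,$$
with $C$ independent of $\varepsilon$. Summing over $i$, we obtain
$$k^{-n}\int_{\{N_n\ge c_2bn\}}\Phi'(W_n)\dd\mu^{\otimes n}\le\frac{k^{-n}}{c_2bn}\int N_n\Phi'(W_n)\dd\mu^{\otimes n}\le\frac{C\varepsilon}{c_2}.$$
Together with \eqref{eq:few}, this bounds $\limsup_nk^{-n}\int\Phi'(W_n)\dd\mu^{\otimes n}$ by $C\varepsilon/c_2$. Now let $\varepsilon\to0$.
\end{proof}

\subsection{The leading eigenvalue}

\begin{proposition}\label{prop:simple}
The number $k$ is an isolated, algebraically simple eigenvalue of $\Gamma_s$ on $C^\alpha(X)$.
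\end{proposition}

\begin{proof}
Integrating \eqref{eq:holder2} and using $Z_n\le Ck^n$, we get the Doeblin--Fortet inequality
\begin{equation}\label{eq:DF}
\|k^{-n}\Gamma_s^nf\|_\alpha\le C\|f\|_\infty+H(n)\,m_\alpha(f),\qquad H(n)\to0 .
\end{equation}
By (F1), the essential spectral radius of $\Gamma_s$ is less than $k$. So the eigenvalue $k$ is isolated and has finite multiplicity. Its eigenspace is $\cc h$ by Lemma \ref{lem:constant}. There is no Jordan block, because the operators $k^{-n}\Gamma_s^n$ are uniformly bounded for $\|\cdot\|_\infty$.
\end{proof}

\section{The analyticity of $s\mapsto k(s)$}\label{sec:analytic}

\begin{lemma}\label{lem:holo}
The map $z\mapsto\Gamma_z$ is holomorphic near $s$, with values in the bounded operators on $C^\alpha(X)$.
\end{lemma}

\begin{proof}
The convex function $t\mapsto\int\Phi_t\dd\mu$ is locally bounded on $I_\mu$. By \eqref{eq:holder2}, the operator norm of $\Gamma_z$ is therefore bounded on a closed polydisc centred at $s$. For fixed $f$ and $x$, the function $z\mapsto\Gamma_zf(x)$ is holomorphic by dominated convergence. Cauchy's formula shows that its Taylor coefficients define operators on $C^\alpha(X)$ whose norms obey the Cauchy estimates. Hence the Taylor series converges in operator norm inside the polydisc.
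\end{proof}

\begin{proof}[Proof of Theorem \ref{th:QM}]
By Lemma \ref{lem:wedge} we may assume {\bf (Cont)}. Proposition \ref{prop:simple}, Lemma \ref{lem:holo} and (F2) provide holomorphic maps $\lambda(z)$ and $h_z=\Pi_zh$ near $s$, with
$$\Gamma_zh_z=\lambda(z)h_z,\qquad\lambda(s)=k(s),\qquad h_s=h .$$
For real $t$, the operators $\Gamma_t$ and $\Pi_t$ preserve real functions. So for $t$ near $s$ the function $h_t$ is real and strictly positive, and $\lambda(t)>0$. Integrating the eigenvalue equation against the measure $\eta_t$ of Proposition \ref{prop:eigen} gives $k(t)\eta_t(h_t)=\lambda(t)\eta_t(h_t)$. Thus $\PP=\log\lambda$ near $s$.
\end{proof}

\section{Decomposition of the pressure into branches}\label{sec:branches}

This section proves Theorem \ref{th:decomp}, so $\mu$ is now arbitrary. Let $M$ be the Zariski closure of $S$. It is a semigroup, and it is stable under rescaling. Fix a composition series as in Section \ref{sec:results}, of total length $D$. It is invariant under $g^\otimes$ for all $g\in M$. In an adapted orthogonal decomposition, $g^\otimes$ is block triangular. Each diagonal block $\tau(g)$ is polynomial and multiplicative in $g\in M$, and $\|\tau(g)\|\le\|g^\otimes\|=\prod_j\|g_j\|$. If $\ell=0$, then all diagonal blocks vanish, so $Z_D=0$ and $\PP=-\infty$.

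We now suppose that $\ell\ge1$, and we fix a nonzero factor $\tau$. By Burnside's theorem, $\tau(T)$ spans the full matrix algebra of that factor.

\subsection{An idempotent of minimal rank}

\begin{lemma}\label{lem:idem}
There is an idempotent $e\in M\cap\cM_*$ with the following property. Write $\det_j(g)$ for the determinant of $e_jg_je_j$ on $\Ima e_j$. There are an integer $N\geq1$ and a finite set $\mathcal E\subset T\times T$ such that, for all $g\in K$,
\begin{equation}\label{eq:null}
\|\tau(g)\|^N\le C\max_{(u,w)\in\mathcal E}\prod_j|{\det}_j(ugw)| .
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in M$, and let $n\ge\max_jd_j$. The tuples which vanish on $\ker g_j^n$ and restrict to automorphisms of $\Ima g_j^n$, for all $j$, form an algebraic group containing $g^n$. By (F3), its identity element $e(g)$ belongs to $M$. Since $g^n=e(g)g^n$, we have $\tau(e(g))\neq0$ whenever $\tr\tau(g)\ne0$. Such $g$ exist by Burnside's theorem. So we can choose an idempotent $e\in M$ with $\tau(e)\ne0$ whose total rank $\sum_j\rank e_j$ is minimal. Necessarily $e\in\cM_*$.

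The set $eMe=\{g\in M:ege=g\}$ is Zariski closed. If $g\in eMe$ and $\det_j(g)=0$ for some $j$, then $e(g)$ has smaller total rank than $e$, and so $\tr\tau(g)=0$. By the Nullstellensatz, there are $N\geq1$ and a polynomial $R$ such that
$$(\tr\tau(g))^N=R(g)\prod_j{\det}_j(g),\qquad g\in eMe .$$
Since $\tau(e)\neq0$, the matrices $\tau(weu)$ with $u,w\in T$ span the full matrix algebra. Choose a finite set $\mathcal E$ of pairs $(u,w)$ for which they already span it. Then
$$\|\tau(g)\|\le C\max_{\mathcal E}|\tr(\tau(weu)\tau(g))|=C\max_{\mathcal E}|\tr\tau(eugwe)| .$$
Finally, $R(eugwe)$ is bounded for $g\in K$.
\end{proof}

\subsection{The measure $\nu_\tau$}
Let $r_j=\rank e_j$ and $r^\tau=r$, and write $\bar g=g^{\wedge r}$. Each $\bar e_j$ is a projection of rank one. So $\bar e_j=x_j\xi_j$, for a vector $x_j$ and a linear form $\xi_j$ with $\xi_jx_j=1$, and we have $\det_j(g)=\xi_j\bar g_jx_j$. Define the affine varieties
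$$Y=\overline{\{\bar gx:g\in M\}}\subset\prod_j\wedge^{r_j}V_j,\qquad Y'=\overline{\{\xi\bar g:g\in M\}}\subset\prod_j(\wedge^{r_j}V_j)^*,$$
where the closures are Zariski closures. Note that $x\in Y$ and $\xi\in Y'$. The letters $a$ and $b$ will denote irreducible components of $Y$ and of $Y'$ respectively. They are stable under rescaling, because the torus is connected.

For $v\in M$, the set $\bar va$ lies in some component of $Y$. Let $v\cdot a$ be the first such component in a fixed enumeration. Similarly, let $b\cdot v$ be the first component of $Y'$ containing $b\bar v$. Both depend measurably on $v$.

Let $E_{a,j}$ and $F_{b,j}$ be the linear spans of the $j$-th projections of $a$ and $b$. A \emph{state} is a pair $q=(a,b)$. We put
$$U_{q,j}=E_{a,j}/(E_{a,j}\cap F_{b,j}^\perp),\qquad U_j=\bigoplus_qU_{q,j},$$
with the quotient norms and the orthogonal sum. Every linear form on $U_{q,j}$ is induced by an element of $F_{b,j}$.

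We have $\bar v_jE_{a,j}\subset E_{v\cdot a,j}$ and $F_{b,j}\bar v_j\subset F_{b\cdot v,j}$. Hence $\bar v_j$ induces a map
$$U_{(a,\,b\cdot v),j}\longrightarrow U_{(v\cdot a,\,b),j}.$$
Extend it by zero on the other summands of $U_j$, and call the resulting tuple $v[a,b]$. We define $\nu=\nu_\tau$ as the sum over $(a,b)$ of the images of $\mu$ under $v\mapsto v[a,b]$. Since $\Phi_{s/r}(v[a,b])\le\Phi_s(v)$, we have $s/r\in I_\nu$ whenever $s\in I_\mu$.

A word $(v_1,\dots,v_n)$ and a pair $(a,b)$ determine a \emph{path} of states $q_i=(a_i,b_i)$ by
\begin{equation}\label{eq:path}
a_0=a,\quad a_i=v_i\cdot a_{i-1},\qquad b_n=b,\quad b_{i-1}=b_i\cdot v_i .
\end{equation}
The product $v_n[a_{n-1},b_n]\cdots v_1[a_0,b_1]$ consists of the maps $U_{q_0,j}\to U_{q_n,j}$ induced by $\bar W_n$. For any other choice of the indices the product is zero, since two consecutive states fail to match. Put
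$$\|g\|_{a,b,j}=\sup\{|\zeta\bar g_jy|:\ y\in E_{a,j},\ \zeta\in F_{b,j},\ \|y\|\le1,\ \|\zeta\|\le1\},\qquad
\Psi_s^\tau(g)=\sum_{a,b}\prod_j\|g\|_{a,b,j}^{s_j/r_j}.$$
There are finitely many states, so the norm of the $j$-th induced map is comparable to $\|W_n\|_{a,b,j}$, uniformly in the word. Therefore
\begin{equation}\label{eq:Psi}
\PP_\nu(s/r)=\lim_{n\to\infty}\frac1n\log\int\Psi_s^\tau(W_n)\dd\mu^{\otimes n}\le\PP_\mu(s).
\end{equation}

\begin{lemma}\label{lem:nuQM}
The measure $\nu$ satisfies {\bf (QM)}.
\end{lemma}

\begin{proof}
Let $q=(a,b)$ and $q'=(a',b')$ be states. For each $j$, let $y_j\in E_{a,j}$ represent a nonzero vector of $U_{q,j}$, and let $\zeta_j\in F_{b',j}$ represent a nonzero form on $U_{q',j}$. We claim that some $u\in T(\nu)$ goes from $q$ to $q'$ and satisfies $\zeta_ju_jy_j\ne0$ for all $j$.

For each $j$, the function $\beta\mapsto\beta_jy_j$ is not identically zero on $b$. Since $b$ is irreducible, the points of $b$ at which none of these functions vanishes, and which lie in no other component, form a nonempty open subset of $Y'$. This subset contains a point $\xi\bar g$ with $g\in M$. The form $\xi_j\bar g_j$ is nonzero on $E_{a,j}$. As $a$ is irreducible, there is $y^0\in a$ with $\xi_j\bar g_jy^0_j\ne0$ for all $j$.

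Symmetrically, there are $g'\in M$ and $\zeta^0\in b'$ such that $\bar g'x$ lies in no component other than $a'$, and such that $\zeta_j\bar g_j'x_j\ne0$ and $\zeta^0_j\bar g'_jx_j\ne0$ for all $j$.

The element $w=g'eg$ of $M$ has $\bar w_j=(\bar g'_jx_j)(\xi_j\bar g_j)$. Hence it satisfies:
\begin{enumerate}
\item[(i)] $\bar wy^0$ lies in no component of $Y$ other than $a'$;
\item[(ii)] $\zeta^0\bar w$ lies in no component of $Y'$ other than $b$;
\item[(iii)] $\zeta_j\bar w_jy_j\ne0$ for all $j$.
\end{enumerate}
These conditions on $w$ are Zariski open and invariant under rescaling. So they hold for an element of $T$, and therefore for $W_n$ on a set of words of positive $\mu^{\otimes n}$-measure, for some $n$. Consider the path determined by such a word and the pair $(a,b')$. We have $\bar W_ny^0\in a_n$ and $\zeta^0\bar W_n\in b_0$. By (i) and (ii), $a_n=a'$ and $b_0=b$, so the path goes from $q$ to $q'$. By (iii), its product $u$ satisfies $\zeta_ju_jy_j\neq0$. For almost every such word, all the factors of $u$ belong to $\supp\nu$. This proves the claim.

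Taking $y=x$, $\zeta=\xi$ and $q=q'$ with $x\in a$ and $\xi\in b$, we see that $S_*(\nu)\ne\emptyset$. Every element of $S_*(\nu)$ goes from a single state to a single state, the same ones for all $j$. Indeed, the tuples of this form make up a closed semigroup which is stable under rescaling. Given $A,B\in S_*(\nu)$, apply the claim to a nonzero vector in the image of each $B_j$ and a nonzero form factoring through each $A_j$. This gives $AuB\in S_*(\nu)$.
\end{proof}

\subsection{Proof of Theorems \ref{th:decomp} and \ref{th:main}}
Fix $s\in I_\mu$, and put $s_-=\min_js_j$ and $s_+=\max_js_j$. By \eqref{eq:Psi}, Lemma \ref{lem:nuQM} and Theorem \ref{th:QM},
$$-\infty<P^*:=\max_\tau\PP_{\nu_\tau}(s/r^\tau)\le\PP(s).$$
It remains to prove that $P^*\ge\PP(s)$. For $g\in S_*$, set $\delta(g)=\max_\tau\|\tau(g)\|/\|g^\otimes\|\in[0,1]$.

Fix $\tau$ and $(u,w)\in\mathcal E$. The points $\bar wx$ and $\xi\bar u$ lie in components $a$ and $b$. Hence $|\det_j(ugw)|\le C\|g\|_{a,b,j}$ for all $j$. For $g\in K$ the numbers $\|g\|_{a,b,j}$ are at most $1$, so \eqref{eq:null} gives $\|\tau(g)\|^{Ns_+}\le C\Psi_s^\tau(g)$. Take $\beta\ge Ns_+$ for the exponents $N$ of all the factors $\tau$. By homogeneity,
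\begin{equation}\label{eq:delta1}
\Phi_s(g)\delta(g)^\beta\le C\sum_\tau\Psi_s^\tau(g),\qquad g\in S_* .
\end{equation}

Next, $g^\otimes$ is the sum of its block diagonal part, which has norm $\delta(g)\|g^\otimes\|$, and of a strictly block triangular part, which has norm at most $2\|g^\otimes\|$. A product of $D$ strictly block triangular matrices vanishes. Let $g^1,\dots,g^D\in S_*$ and $g=g^D\cdots g^1$. Expanding the product $g^\otimes$, we obtain
$$\prod_j\theta_j\le C\max_i\delta(g^i),\qquad\text{where }\theta_j=\frac{\|g_j\|}{\prod_i\|g^i_j\|}\le1 .$$
Since $\prod_j\theta_j^{s_j}\le(\prod_j\theta_j)^{s_-}$, this yields
$$\Phi_s(g^D\cdots g^1)\le C\prod_i\Phi_s(g^i)\sum_i\delta(g^i)^{s_-}.$$
Integrate this over $D$ consecutive words of length $n$. Then apply Jensen's inequality, with $s_-/\beta\le1$, followed by \eqref{eq:delta1}:
$$Z_{Dn}\le CZ_n^{D-1}\int\Phi_s(W_n)\delta(W_n)^{s_-}\dd\mu^{\otimes n}
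\le CZ_n^D\Big(\frac1{Z_n}\sum_\tau\int\Psi_s^\tau(W_n)\dd\mu^{\otimes n}\Big)^{s_-/\beta}.$$
Taking logarithms, dividing by $n$ and using \eqref{eq:Psi}, we find
$$D\PP(s)\le D\PP(s)+\frac{s_-}{\beta}\big(P^*-\PP(s)\big).$$
Thus $P^*\geq\PP(s)$, and Theorem \ref{th:decomp} is proved. Theorem \ref{th:main} follows from Theorem \ref{th:QM}, the branches being the functions $s\mapsto\PP_{\nu_\tau}(s/r^\tau)$. \qed

\section{Invertible matrices and vanishing exponents}\label{sec:invertible}

In this section $\mu$ is as in Theorem \ref{th:boundary}. We fix a factor $\tau$ and keep the notation $e$, $U_{q,j}$, $\nu$ of Section \ref{sec:branches}. When an exponent vanishes, the function $\Phi'$ of Proposition \ref{prop:contract} need not be submultiplicative. We replace that proposition by Furstenberg's martingale argument and Le Page's contraction argument, as presented in \cite{BL85,BQ16}, and we adapt them to the measures $\qq_x$.

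\subsection{The structure of a branch}
By (F3), $G=M\cap\prod_jGL(V_j)$ is an algebraic group, and it is Zariski dense in $M$. Let $G^0$ be its identity component. The components of $Y$ and $Y'$ are the Zariski closures of the orbits of $x$ and $\xi$ under the cosets of $G^0$. They are permuted by $G$ and fixed by $G^0$. Thus $G$ acts on the states by $g\cdot(a,b)=(g\cdot a,b\cdot g^{-1})$, and $g\in G$ induces isomorphisms
$$g^q_j:U_{q,j}\to U_{g\cdot q,j}.$$
From now on we keep only the states with $U_{q,j}\neq0$ for all $j$. Then $\nu$ is the sum over $q$ of the images of $\mu$ under the continuous maps $v\mapsto v^q$.

\begin{lemma}\label{lem:G0}
The group $G^0$ acts irreducibly on every $U_{q,j}$.
\end{lemma}

\begin{proof}
The idempotent $e$ lies in the Zariski closure of a coset of $G^0$. Since it equals all its powers, it lies in the Zariski closure of $G^0$. Let $q=(a,b)$, where $a$ and $b$ correspond to cosets $\mathcal C_a$ and $\mathcal C_b$. Repeat the proof of Lemma \ref{lem:nuQM} with $q'=q$. Whatever $y$ and $\zeta$ are, we can take $g\in\mathcal C_b$ and $g'\in\mathcal C_a$. Then $g'eg$ lies in the Zariski closure of the fixed coset $\mathcal C=\mathcal C_a\mathcal C_b$. So an element of $\mathcal C$ satisfies (i)--(iii). By (i) and (ii), $\mathcal C$ fixes $q$. By (iii), the images under $\mathcal C$ of any nonzero vector of $U_{q,j}$ span $U_{q,j}$. The same is then true for $G^0$.
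\end{proof}

Apply Lemma \ref{lem:wedge} to $\nu$. Let $r'_j$ be the resulting ranks, let $\nu'$ be the resulting measure, and write $\hat g=g^{\wedge r'}$. In the rest of this section, $X$, $\Gamma_z$ and $k$ refer to $\nu'$. It suffices to continue $\log k$ analytically near each point $s\in[0,\infty)^m$.

A point of $X$ is identified with a tuple of subspaces $(\Ima B_j)_j$, where $B\in S_*(\nu)$ has ranks $r'_j$. Hence $X$ is a disjoint union of compact sets $X_q$, at mutual distance $1$. For $x\in X_q$ and letters $v_i\in\supp\mu$, we now write $W_n=(v_n\cdots v_1)^q$ and $x^n=\hat W_n\cdot x$. Then
$$\Gamma_zf(x)=\int\Phi_z(\hat W_1,x)f(x^1)\dd\mu(v_1).$$
The maps $x\mapsto x^1$ and $x\mapsto\log\|\hat W_{1,j}x_j\|$ are bounded and Lipschitz, uniformly in $v_1\in\supp\mu$. As in Lemma \ref{lem:holo}, it follows that $z\mapsto\Gamma_z$ is holomorphic on all of $\cc^m$, on every space $C^\alpha(X)$ with $\alpha\le1$.

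Fix $s\in[0,\infty)^m$, and take $\alpha\in(0,1]$ with $2\alpha<s_j$ whenever $s_j>0$. We define $\Phi_s$, $Z_n$ and $k=k(s)$ with the convention $0^0=0$. Lemma \ref{lem:lower} remains valid, since its proof uses only lower semicontinuity. For $g\in T(\nu')\cap\cM_*$, the function $\Phi_s(g,\cdot)$ vanishes outside a single $X_q$, and on $X_q$ it involves only the indices with $s_j>0$. So \eqref{eq:holder1} holds for these $g$, with $z=s$. The proofs of Proposition \ref{prop:eigen} and Lemma \ref{lem:constant} now apply unchanged. We regard $\qq_x$ as a measure on sequences of letters. Its density on $\mathcal F_l$ with respect to $\mu^{\otimes l}$ is bounded below by a positive constant depending only on $l$.

\subsection{Almost sure contraction}

\begin{lemma}\label{lem:furst}
Let $x,y\in X_q$. Then $\qq_x$-almost surely, for every $j$,
$$\kappa_j(\hat W_n)\to0\qquad\text{and}\qquad\inf_n\frac{\|\hat W_{n,j}y_j\|}{\|\hat W_{n,j}\|}>0 .$$
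\end{lemma}

\begin{proof}
Fix $j$. For a measure $\rho$ on a projective space of linear forms, we write $\rho A$ for its image under $\zeta\mapsto\zeta\circ A$.

\emph{Step 1: a stationary family.} For each state $q$, choose a probability measure $\lambda_q$ on $\Proj(U_{q,j}^*)$. For $x\in X_q$, put
$$\rho_x^{(n)}=k^{-n}\int\Phi_s(\hat W_n,x)\;\lambda_{v_n\cdots v_1\cdot q}W_{n,j}\dd\mu^{\otimes n}.$$
This measure has mass $k^{-n}\Gamma_s^n1(x)$. By \eqref{eq:holder1} and the bound $Z_n\le Ck^n$, it is $\alpha$-H\"older in $x$ for the total variation norm, uniformly in $n$. By Ascoli's theorem we can take a weak limit of the Ces\`aro means, along a subsequence of the one defining $h$. Dividing this limit by $h(x)$, we obtain probability measures $\rho_x$ on $\Proj(U_{q,j}^*)$. They are continuous in $x$ for the total variation norm, and
\begin{equation}\label{eq:stat}
\rho_x=\ee_x[\rho_{x^1}W_{1,j}] .
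\end{equation}

\emph{Step 2: no $\rho_x$ charges a proper subspace.} Suppose the contrary. Consider the proper subspaces $E$ of the least dimension for which some $\rho_x(E)$ is positive. Let $\gamma>0$ be the supremum of $\rho_x(E)$ over all $x$ and all such $E$. Two distinct subspaces of this dimension meet in a null set for every $\rho_x$. By compactness of $X$ and continuity in total variation, only finitely many $E$ satisfy $\sup_x\rho_x(E)>\gamma/2$. So the supremum is attained, and the set $\mathcal S$ of subspaces attaining it is finite.

If $\rho_x(E)=\gamma$ with $x\in X_q$, then \eqref{eq:stat} shows that $E(v_j^q)^{-1}\in\mathcal S$ for $\mu$-almost every $v$. By continuity this holds for all $v\in\supp\mu$. The finite set $\mathcal S$ is thus permuted by $T$, and hence by $G$. Its elements are fixed by $G^0$, which contradicts Lemma \ref{lem:G0}.

Consequently, $\rho_xA$ is well defined and weakly continuous in $(x,A)$, for $x\in X_q$ and nonzero linear maps $A$ with values in $U_{q,j}$. Moreover, the annihilator of its support is $\ker A$.

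\emph{Step 3: the martingale.} By \eqref{eq:stat}, $\rho_{x^n}W_{n,j}$ is a bounded measure-valued martingale under $\qq_x$. It converges almost surely to a random probability measure $\rho_\infty$, whose mean is $\rho_x$. For a continuous function $f$ and a fixed $l$, the increments of $(\rho_{x^n}W_{n,j})(f)$ over $l$ steps are square summable in $L^2$. We use the lower bound on the density of $\qq_{x^n}$ on $\mathcal F_l$. It shows that, almost surely, for all $l$ and all $f$ in a countable dense set,
\begin{equation}\label{eq:incr}
\int\big|(\rho_{\hat u\cdot x^n}u_jW_{n,j})(f)-(\rho_{x^n}W_{n,j})(f)\big|^2\dd\mu^{\otimes l}\longrightarrow0 .
\end{equation}
Here $u$ is the product of $l$ letters, acting from the state of $x^n$.

Let $A\in K(\nu)$ be any limit point of the tuples $(W_{n,i}/\|W_{n,i}\|)_i$. Passing to a further subsequence, we may assume that $x^n\to x'$. By \eqref{eq:incr}, Fatou's lemma and Step 2,
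$$\rho_{\hat u\cdot x'}\,u_jA_j=\rho_{x'}A_j=\rho_\infty$$
for almost every $u$. By continuity, this holds for every $u\in T(\nu)\cap\cM_*$ starting from the state of $x'$.

By {\bf (QM)}, there is $B\in S_*(\nu)$ of ranks $r'_i$ with $BA\in S_*(\nu)$. It is a limit of rescalings of such elements $u$, and we may assume that the points $\hat u\cdot x'$ converge to some $x''$. Then $\rho_{x''}B_jA_j=\rho_\infty$. So, inside $U_{q,j}$, both $\ker A_j$ and $\ker B_jA_j$ are equal to the annihilator $N_j$ of the support of $\rho_\infty$. In particular $\rank A_j=r'_j$, so $\hat A_j$ has rank one. As $A$ was an arbitrary limit point, $\kappa_j(\hat W_n)\to0$.

\emph{Step 4: the lower bound.} For each $j$, fix a nonzero vector $w_j$ in the subspace $y_j$. If $w_j\in N_j$, then $\rho_\infty$ is carried by the hyperplane $w_j^\perp$. This has probability zero, because $\rho_x(w_j^\perp)=0$. Hence, almost surely, every limit point $A$ satisfies $A_jw_j\ne0$ for all $j$. Write $y=(\Ima B'_j)_j$ with $B'\in S_*(\nu)$. Then $AB'\in S_*(\nu)$, so $\rank A_jB'_j\geq r'_j$ by Lemma \ref{lem:wedge}. This means that $A_j$ is injective on $y_j$. The ratios in the statement are therefore positive, and none of their limit points is zero.
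\end{proof}

\subsection{Proof of Theorem \ref{th:boundary} and Corollary \ref{cor:svp}}

\begin{proof}[Proof of Theorem \ref{th:boundary}]
Fix $j$. Consider the compact space of triples $(x,y,\omega)$, where $x,y\in X_q$ and $\omega\in\Proj(\wedge^2(\wedge^{r_j'}U_{q,j}))$ for some state $q$. If this space is empty, the $j$-th coordinate is constant on each $X_q$ and can be ignored. Under $\qq_x$, the images of a triple by $\hat W_n$ form a Feller Markov chain. The sequence
$$\Sigma_n=\log\frac{\|({\wedge^2}\hat W_{n,j})\,\omega\|}{\|\hat W_{n,j}x_j\|\,\|\hat W_{n,j}y_j\|}$$
is an additive cocycle over this chain, with bounded continuous increments. By Lemma \ref{lem:furst}, $\Sigma_n\to-\infty$ almost surely from every starting point. By (F4), $\Sigma_1$ has negative mean under every stationary probability measure.

It follows that $\sup\ee_x\Sigma_n<0$ for some $n$, the supremum being over starting triples. Otherwise, for each $n$ we could choose a triple with $\ee_x\Sigma_n\geq0$ and average the laws of the first $n$ positions of the chain. A weak limit of these averages would be stationary, with nonnegative mean.

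For this $n$ the variable $\Sigma_n$ is bounded, so $\sup\ee_xe^{\alpha\Sigma_n}<1$ if $\alpha$ is small enough. The sequence $\sup\ee_xe^{\alpha\Sigma_n}$ is submultiplicative, so it tends to $0$. Choose $\alpha$ small enough for all $j$, and take $\omega=x_j\wedge y_j$. We obtain
$$\ee_x\big[d(\hat W_n\cdot x,\hat W_n\cdot y)^\alpha\big]\le\varepsilon_n\,d(x,y)^\alpha\quad(x,y\in X_q),\qquad\varepsilon_n\to0 .$$
Together with \eqref{eq:holder1} and $Z_n\le Ck^n$, this gives
$$k^{-n}|\Gamma_s^nf(x)-\Gamma_s^nf(y)|\le C\big(\|f\|_\infty+\varepsilon_nm_\alpha(f)\big)\,d(x,y)^\alpha .$$
For points in different states the same bound is immediate, since $d(x,y)=1$. So \eqref{eq:DF} holds with $C\varepsilon_n$ in place of $H(n)$, and Proposition \ref{prop:simple} holds at $s$.

The proof of Theorem \ref{th:QM} now gives a positive real analytic function $\lambda$ near $s$, such that $\lambda(t)=k(t)$ at all nearby points $t\in(0,\infty)^m$. Then $\log\lambda$ is the required continuation.
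\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:svp}]
For $t\in(i,i+1)$, apply Theorem \ref{th:main} with $m=2$, $s=(i+1-t,t-i)$, and $\mu$ the sum of the Dirac masses at the pairs $(\wedge^iA_n,\wedge^{i+1}A_n)$. After removing repeated branches, a phase transition can occur only at a zero of the difference of two distinct branches. These zeros are isolated in $(i,i+1)$, which proves (1).

If the matrices are invertible, Theorem \ref{th:boundary} shows that the differences are analytic near $[i,i+1]$. They then have finitely many zeros in this interval. For $t>d$, the function $\PP_{\rm sv}(t)=\log\sum_n|\det A_n|^{t/d}$ is analytic. This proves (2).
\end{proof}

\section{Examples}\label{sec:examples}

This section proves Proposition \ref{prop:sharp}.

\subsection{The number of branches is optimal}
Let $\mathbf i=(i_1,\dots,i_m)$ with $1\le i_j\le d_j$. Let $g^{\mathbf i}$ be the tuple whose $j$-th component is $\exp(i_j)$ times the projection onto the $i_j$-th coordinate axis. Take
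$$\mu=\sum_{\mathbf i}\exp(-|\mathbf i|^2/2)\,\delta_{g^{\mathbf i}} .$$
A product involving two different letters has a zero component. Therefore
$$\PP(s)=\max_{\mathbf i}\big(\langle s,\mathbf i\rangle-|\mathbf i|^2/2\big),$$
and the index $\mathbf i$ is the only maximiser near $s=\mathbf i$. Suppose that $\PP$ is the maximum of finitely many analytic functions on $(0,\infty)^m$. Each of the $d_1\cdots d_m$ affine functions above agrees with one of them on an open set, and hence everywhere. This proves (1).

\subsection{Infinitely many phase transitions}
Let $R_\theta$ be the plane rotation of angle $\theta\in(0,\pi)$, and let $E=\operatorname{diag}(1,0)$. Let $k_\theta$ be the function $k$ of the measure $\delta_{R_\theta}+\delta_E$. This pair of matrices is irreducible, so $k_\theta$ is analytic on $(0,\infty)$ by Corollary \ref{cor:irr}.

We have $ER_\theta^nE=\cos(n\theta)E$. Splitting words at the occurrences of $E$, we get, for small $z>0$,
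$$\sum_{n\ge0}Z_n(s)z^n=\frac1{1-z}+\frac z{(1-z)^2\,(1-F(z))},\qquad F(z)=\sum_{n\ge0}|\cos n\theta|^sz^{n+1}.$$
Since $\cos n\theta$ does not tend to $0$, the function $F$ increases from $0$ to $\infty$ on $[0,1)$. Thus $1/k_\theta(s)$ is the unique solution of $F(z)=1$ in $(0,1)$. In particular, $k_\theta(s)$ is continuous in $\theta$.

If $\theta/\pi$ is irrational, then $F(z)$ increases to $z/(1-z)$ as $s\downarrow0$, so $k_\theta(s)\to2$. If $\cos n\theta=0$ for some $n$, then $F(z)\le z/(1-z)-z^{n+1}$, so $\sup_sk_\theta(s)<2$. Both kinds of angles are dense in $(0,\pi)$. Hence, for every $N$, the open set
$$\{(\theta,\theta')\in(0,\pi)^2:\ k_\theta(s)<k_{\theta'}(s)\text{ for some }s\in(0,1/N)\}$$
is dense. So is the set obtained by exchanging $\theta$ and $\theta'$. By Baire's theorem, there is a pair $(\theta,\theta')$ for which $k_\theta-k_{\theta'}$ takes both signs in every interval $(0,\varepsilon)$.

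Now take $A_1=R_\theta\oplus R_{\theta'}$ and $A_2=E\oplus E$. The pressure of $\delta_{A_1}+\delta_{A_2}$ is $\max(\log k_\theta,\log k_{\theta'})$, and it equals $\PP_{\rm sv}$ on $(0,1)$. Suppose that it were analytic on some interval $(0,\varepsilon)$. It agrees with $\log k_\theta$ on an open subinterval, so it would agree with it on all of $(0,\varepsilon)$. This would force $k_\theta\ge k_{\theta'}$ there, a contradiction. So phase transitions accumulate at $0$, which proves (2). Multiplying $A_1$ and $A_2$ by $1/2$ gives an example made of contractions.

\end{document}
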